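\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Div}{div}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nonexistence of entropy solutions with small data]
{On the nonexistence of entropy solutions\\ with small data for strictly hyperbolic\\ systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a strictly hyperbolic system of four conservation laws in one space dimension, with a smooth flux and a uniformly convex entropy on the whole of $\R^4$. For this system there are compactly supported data, arbitrarily small in $L^\infty$, which admit no bounded entropy solution on any time interval. Hence, in the general existence theorem for strictly hyperbolic systems, small total variation cannot be replaced by small oscillation. The same data are uniform limits of $BV$ data having global and uniformly small entropy solutions. The system is triangular, and reduces to a system with a discontinuous, divergence--free flux.
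\end{abstract}

\maketitle

\section{Introduction}

Conservation laws with discontinuous flux arise naturally from triangular systems, where a first unknown is computed on its own and then enters the remaining equations as a rough coefficient. When a single equation remains, Panov \cite{Pan2} proved existence for nondegenerate fluxes whose divergence is a measure. Uniqueness has been obtained under structural assumptions in \cite{CD,CDD,CDDG} (see also \cite{Mit}). Crasta and De Cicco \cite{CD} proposed this theory as a way to attack triangular systems whose first component is not of bounded variation.

In this paper we show that, when several equations remain, the Cauchy problem may have no solution, however small the data are. This gives a negative answer to a basic question about the problem
\begin{equation}\label{f:sys}
U_t+F(U)_x=0,\qquad U(0,\cdot)=U_0,\qquad U(t,x)\in\R^m .
\end{equation}
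The question is whether strict hyperbolicity and a convex entropy guarantee existence for data which are small in $L^\infty$.

\medskip
We first review what is known. If $U_0$ has small total variation, a global entropy solution exists. This was proved by Glimm \cite{Gl} for genuinely nonlinear or linearly degenerate fields, and by Bianchini and Bressan \cite{BB} for every strictly hyperbolic system. For genuinely nonlinear systems with $m=2$, small oscillation is enough, by the theorem of Glimm and Lax \cite{GL} and its extension \cite{BCM}. Compensated compactness \cite{DP1} gives further results for $m=2$. For general systems, bounded approximations satisfying an entropy inequality are only known to converge to measure--valued solutions \cite{DP2}.

The closest negative results concern the growth of norms. Joly, M\'etivier and Rauch \cite{JMR} showed that resonances can amplify small data by arbitrarily large factors when $m=3$. Blow--up in finite time was found in \cite{Je,BJ}, for systems with no strictly convex entropy, and in \cite{Kr} for the total variation of Liu--admissible solutions of a $p$--system. We refer to \cite{Br2} for a survey. In two space dimensions, Bressan \cite{Br1} proved ill--posedness in $L^\infty$ by a mixing construction. We are not aware of an earlier counterexample to existence for small data in one dimension in the presence of a convex entropy.

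\begin{definition}\label{d:sol}
Let $(\eta,q)$ be an entropy pair, i.e.\ $Dq=D\eta\,DF$. A bounded entropy solution of \eqref{f:sys} on $(0,T)$ is a weak solution $U\in L^\infty((0,T)\times\R)$ such that
\[
\iint\big(\eta(U)\varphi_t+q(U)\varphi_x\big)\,dx\,dt+\int\eta(U_0)\,\varphi(0,\cdot)\,dx\ge0
\]
for every nonnegative $\varphi\in C^1_c([0,T)\times\R)$.
\end{definition}

Only one entropy is used, and no traces or bounds on the variation are required. Our result is the following.

\begin{theorem}\label{t:main}
There exist $F\in C^\infty(\R^4;\R^4)$ and a smooth entropy pair $(\eta,q)$ such that the eigenvalues of $DF$ are real, bounded and uniformly separated, $D^2\eta$ is bounded and uniformly positive definite, and the following holds. For every $\varepsilon>0$ there is a datum $U_0$ such that:
\begin{itemize}
\item[(a)] $U_0$ has compact support, $\|U_0\|_\infty\le\varepsilon$, $U_0(x)\to0$ as $x\to0$, and $U_0$ has bounded variation outside every neighborhood of the origin;
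\item[(b)] for every $T>0$, problem \eqref{f:sys} has no bounded entropy solution on $(0,T)$;
\item[(c)] there are data $U_0^n\in BV(\R)$, converging uniformly to $U_0$, which admit global entropy solutions $U^n$ with $\|U^n\|_\infty\le\varepsilon$.
\end{itemize}
\end{theorem}

The flux does not depend on $\varepsilon$, and $DF$ can be taken uniformly as close as we wish to a constant diagonal matrix. Statement (b) excludes bounded solutions of any size. Statement (c) shows that the obstruction is oscillation rather than growth. The limits of the result are discussed in Remark~\ref{r:limits}.

\medskip
Let us describe the idea. The first equation is linear. Its solution switches the other three equations among a list of systems which share one entropy and whose bounded entropy solutions can all be computed. We arrange infinitely many stages, accumulating at the initial time, which act on one component $w$ in a short interval behind a front. Each stage keeps a limited amount of the mass of $w$ and then produces many signed copies of it. This increases the $L^1$ norm of $w$ much more than the sup norm of its primitive. Tiny additional masses, placed in the data, prevent $w$ from vanishing. Since every stage is preceded by infinitely many others, $w$ should have a definite $L^1$ norm and yet be the weak limit of functions with a much smaller norm. This is impossible.

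The scheme is in the spirit of Dieudonn\'e's counterexample to Peano's theorem in infinite dimension \cite{Di}. We use Godunov's symmetric form \cite{Go}, a linearly degenerate system of Keyfitz--Kranzer type \cite{KK} solved in Lagrangian coordinates as in \cite{Wa}, and the single entropy argument of \cite{DOW} (see also \cite{Pan1}). The signed copies come from the familiar fact that a difference scheme can be stable in $L^2$ and unstable in $L^1$ and $L^\infty$ \cite{Th}.

\medskip
The paper is organized as follows. In Section~\ref{s:sys} we define the system and reduce it to a problem with discontinuous flux. Section~\ref{s:prel} contains the preliminary results on its solutions. In Section~\ref{s:op} we describe the operations which make up a stage. Finally, in Section~\ref{s:main} we construct the datum and prove Theorem~\ref{t:main}.

\section{The system}\label{s:sys}

\subsection{The gates}
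We write $W=(v,w,y)\in\R^3$, we denote by $|W|_\infty$ the maximum norm, and we set $\phi_0(W):=\frac12(w^2-y^2)$. The system $W_s+(\nabla\phi_0(W))_x=0$ transports $v,w,y$ with speeds $0,1,-1$. We call this the \emph{free motion}.

Fix $H\in C^\infty(\R)$ with $H=0$ on $(-\infty,0]$ and $H'''>0$ on $(0,\infty)$. For every integer $k\ge1$ we consider the following potentials, called the \emph{gates of level $k$}. They depend on small positive parameters $\kappa=\kappa_k\le1/(4k)$, $\theta=\theta_k\le1/10$ and $\gamma=\gamma_k$.
\begin{itemize}
\item[(K)] $\displaystyle\frac{w^2}{\rho+1+\kappa v}-\frac{y^2}{2}$, where $\rho:=\sqrt{(1+\kappa v)^2+\kappa^2w^2}$;
\item[(R$_\pm$)] $\frac12(w\cos\theta\pm y\sin\theta)^2-\frac12(y\cos\theta\mp w\sin\theta)^2$;
\item[(D)] $\phi_0(W)-\gamma H(\pm u-\beta)$, where $u\in\{v,w,y\}$ and $\beta\in\{1,2^{-1},\dots,2^{-k}\}$.
\end{itemize}
Each level contains finitely many gates. They converge smoothly to $\phi_0$ on $[-2k,2k]^3$ as the parameters tend to zero.

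\subsection{The flux and the entropy}
Enumerate the gates as $\phi_1,\phi_2,\dots$, by increasing level. Let $\zeta\in C_c^\infty((-2,2)^3)$ be equal to $1$ near $[-1,1]^3$. Let $\chi_n\in C_c^\infty((0,1))$ have disjoint supports, with $\chi_n(2^{-n})=1$. Denoting by $k(n)$ the level of $\phi_n$, we define
\[
\phi(c,W):=\phi_0(W)+\sum_{n\ge1}\chi_n(c)\,\zeta\big(W/k(n)\big)\big(\phi_n(W)-\phi_0(W)\big).
\]
We choose the parameters so small that the $n$-th term has $C^{n+3}$ norm at most $\epsilon_02^{-n}$, where $\epsilon_0$ is a small absolute constant. Then $\phi$ is smooth, $\phi(0,\cdot)=\phi_0$, and $\phi(2^{-n},W)=\phi_n(W)$ for $|W|_\infty\le k(n)$. Set
\[
G:=\nabla_W\phi,\qquad Q:=W\cdot G-\phi .
\]
For small $\epsilon_0$ we have $|G-\nabla\phi_0|\le1$ and $\|D_WG\|\le2$. In particular $W\mapsto V:=W+\frac14G(c,W)$ is a diffeomorphism of $\R^3$. We define
\begin{equation}\label{f:F}
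\begin{gathered}
U:=(c,V),\qquad F(U):=\big(4c,\,G(c,W)\big),\\
\eta:=\tfrac12|W|^2+\tfrac14Q+\tfrac12c^2,\qquad q:=Q+2c^2 .
\end{gathered}
\end{equation}

\begin{proposition}
For $\epsilon_0$ small, $(\eta,q)$ is an entropy pair for $F$, the eigenvalues of $DF$ are real, bounded and uniformly separated, and $D^2\eta$ is bounded and uniformly positive definite.
\end{proposition}

\begin{proof}
We have $dQ=W\cdot dG-\phi_c\,dc$, hence $d\eta=W\cdot dV+(c-\frac14\phi_c)\,dc$. It follows that $D\eta\,dF=W\cdot dG+(4c-\phi_c)\,dc=dq$.

As $\epsilon_0\to0$, the matrices $DF$ and $D^2\eta$ converge uniformly on $\R^4$ to those corresponding to $\phi=\phi_0$. These are $\operatorname{diag}(4,0,\frac45,-\frac43)$ and $\operatorname{diag}(1,1,\frac45,\frac43)$.
\end{proof}

\subsection{Reduction to a problem with discontinuous flux}\label{ss:red}
Fix $b=2^{-m}\le1/32$. A \emph{program} is a function $\bar c\colon\R\to\{0\}\cup\{2^{-n}:n\ge1\}$, with compact support in $[0,\infty)$, which is piecewise constant with finitely many jumps outside every neighborhood of $0$. We say that the gate $\phi_n$ \emph{acts} when $\bar c=2^{-n}$. Gates (D) will only be used with $\beta\ge b$.

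Let $\bar W=(\bar v,\bar w,0)$ be compactly supported in $[0,\infty)$ and locally Lipschitz in $(0,\infty)$, with $|\bar W|_\infty\le b$. We consider the datum
\begin{equation}\label{f:U0}
U_0(x):=\begin{cases}
\big(\bar c(-x/4),\,0,\,0,\,0\big),&x<0,\\
\big(0,\,\bar v(x),\,\tfrac54\bar w(\tfrac54x),\,0\big),&x>0 .
\end{cases}
\end{equation}
In the variables $(s,x)$, with $s:=t-x/4$, we are led to the problem
\begin{equation}\label{f:P}
W_s+G(\bar c(s),W)_x=0,\qquad\big(\tfrac12|W|^2\big)_s+Q(\bar c(s),W)_x\le0,\qquad W(0,\cdot)=\bar W .
\end{equation}
A \emph{solution} of \eqref{f:P} is a bounded function satisfying these relations in the weak sense, with the initial terms as in Definition~\ref{d:sol}. We always take the representative which is weakly continuous in $s$. Observe that, for every frozen $W$, the field $(W,G(\bar c(s),W))$ has zero divergence in $(s,x)$. Observe also that
\begin{equation}\label{f:zero}
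G\big(\bar c(s),(v,0,0)\big)=0,\qquad Q\big(\bar c(s),(v,0,0)\big)=0\qquad\text{if }|v|\le b .
\end{equation}

\begin{lemma}\label{l:red}
A bounded entropy solution of \eqref{f:sys} on $(0,T)$, with datum \eqref{f:U0}, gives a solution of \eqref{f:P} in the region $\{s>0,\ s+x/4<T\}$. Conversely, a solution of \eqref{f:P} in $\{s>0\}$ which vanishes for $x<-2s$ gives a global bounded entropy solution of \eqref{f:sys}.
\end{lemma}

\begin{proof}
The first equation of \eqref{f:sys} is linear, so $c=\bar c(s)$. In the new variables $\partial_t$ becomes $\partial_s$, and $\partial_x$ becomes $\partial_x-\frac14\partial_s$. By \eqref{f:F}, the other equations and the entropy inequality become the first two relations in \eqref{f:P}.

For $s<0<t$ the motion is free, hence $W=(\bar v(x),\bar w(x-s),0)$. Extend $W$ by this formula to all $s<0$, and by zero to $\{t<0<s\}$. The initial terms on $\{t=0\}$ cancel, so the two relations hold across this line. Restricting to $s>0$ we get \eqref{f:P}. The converse follows by the same gluing.
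\end{proof}

\section{Preliminary results}\label{s:prel}

\subsection{Finite speed of propagation}

\begin{lemma}\label{l:cone}
Let $W$ solve \eqref{f:P}. Assume that $\bar w=0$ and that $\bar v$ is Lipschitz on $(x_1,x_2)$. Then $W(s,x)=(\bar v(x),0,0)$ for $x_1+2s<x<x_2-2s$.
\end{lemma}

\begin{proof}
This is the relative entropy argument \cite[Ch.~5]{Daf}. Set $e:=\frac12|W-\bar W|^2$ and $\mathcal Q:=Q-\bar v\,G_1$, where $G_1$ is the first component of $G$. By \eqref{f:P},
\[
e_s+\mathcal Q_x\le-\bar v'\,G_1(\bar c,W).
\]
By \eqref{f:zero} and $\|D_WG\|\le2$ we have $|\mathcal Q|\le2e$. Since $D_WG$ is symmetric, \eqref{f:zero} also gives $\nabla_WG_1(\bar c,\bar W)=0$, so that $|G_1|\le Ce$. We conclude by Gronwall's lemma on the triangle.
\end{proof}

In particular $W=0$ for $x<-2s$. If $W$ vanishes on a rectangle $(0,S)\times(x_1,x_2)$, then by \eqref{f:zero} we may replace $W$ and $\bar W$ by zero for $x>x_1$. This gives a solution on the whole strip $(0,S)\times\R$. We call it \emph{cutting} $W$ at $x_1$.

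\subsection{The action of a single gate}
In the rest of this section and in the next one, $W$ is a solution on a strip $(0,S)\times\R$, and we make the following assumption:
\begin{equation}\label{f:range}
\text{every gate acting before time $S$ has level at least }\operatorname{ess\,sup}|W|_\infty .
\end{equation}
Thus the cut--off $\zeta$ plays no role. The free motion and the gates (R$_\pm$) are linear systems with constant coefficients, whose weak solutions are explicit.

\begin{lemma}\label{l:K}
While the gate {\rm(K)} acts, $y$ moves freely, $\rho$ does not depend on $s$, and $w/\rho$ is constant along the curves $\int_0^x\rho\,dx'-s=\text{\rm const}$. Conversely, these rules define a weak solution which conserves the entropy, as long as $|W|_\infty\le k$.
\end{lemma}

\begin{proof}
Set $A:=1+\kappa v\ge1/2$ and $B:=\kappa w$. The potential equals $\kappa^{-2}(\rho-A)-y^2/2$, so the equations for $v,w$ read
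\[
A_s+(A/\rho)_x=0,\qquad B_s+(B/\rho)_x=0 .
\]
Let $m,n$ be Lipschitz functions with $(m_s,m_x)=(-A/\rho,A)$ and $(n_s,n_x)=(-B/\rho,B)$. The map $(s,x)\mapsto(s,m)$ is bi--Lipschitz, and $\nabla n=(B/A)\nabla m$. Hence $n$ depends only on $m$, and so does $B/A=:g(m)$.

If $\mathcal R'=\sqrt{1+g^2}$, then $\nabla\mathcal R(m)=(\rho/A)\nabla m=(-1,\rho)$. Therefore $\rho_s=0$, and $\mathcal R(m)=\int_0^x\rho\,dx'-s$ up to a constant. Since $w/\rho$ is a function of $B/A$, the first statement follows.

Conversely, the rules imply that $A/\rho$ and $B/\rho$ solve $(\rho z)_s+z_x=0$, which gives the two equations. The entropy is conserved because $\kappa^2(v^2+w^2)=\rho^2-2A+1$.
\end{proof}

\begin{lemma}\label{l:D}
Let a gate {\rm(D)} of level $k$ act on the component $u$ for $0<s-s_0<\tau$, and use the frame moving with the free speed of $u$. Then the other two components move freely, and $u$ is the Kruzhkov solution of
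\[
u_s+f(u)_x=0,\qquad f(u):=\mp\gamma H'(\pm u-\beta).
\]
In particular, the maximum principle holds. Moreover:
\begin{itemize}
\item[(a)] if $|u(s_0,\cdot)|\le\beta$ on a half--line $(x_0,\infty)$, then $u$ does not change there;
\item[(b)] let $\psi$ be the primitive of $u$, and let $|\psi(s_0,\cdot)-\psi^0|\le P$ for some $\beta$--Lipschitz function $\psi^0$. Then this bound persists, and $\pm u(s_0+\tau,\cdot)\le2\beta$ if $\tau\ge C_kP$.
\end{itemize}
\end{lemma}

\begin{proof}
Changing the sign of $u$ if necessary, we may assume $f(u)=\gamma H'(-u-\beta)$. This function is convex, nonnegative and nonincreasing. The other two components solve linear transport equations, so their squares are conserved. Hence $e(u)_s+p(u)_x\le0$, where $e=u^2/2$ and $p'=uf'$.

\smallskip\noindent
\textsl{Step 1.} Following \cite{DOW}, we show that $\psi$ is a viscosity solution of $\psi_s+f(\psi_x)=0$. The equation holds a.e.\ and $f$ is convex, so $\psi$ is a subsolution.

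Let $\varphi$ be smooth, and let $\psi-\varphi$ have a strict local minimum, equal to $0$, at a point $z_0$. For small $\delta>0$, the function $(\varphi+\delta-\psi)_+$ is Lipschitz and compactly supported near $z_0$. Its gradient has zero integral, and it is an admissible test function in the entropy inequality. Let $\langle\cdot\rangle$ denote the average with respect to a weak limit, as $\delta\to0$, of the normalized distributions of $u$ on the sets where this function is positive. We obtain
\[
\langle u\rangle=\varphi_x(z_0),\qquad\langle f\rangle=-\varphi_s(z_0),\qquad
\big\langle e\,(f-\langle f\rangle)\big\rangle-\big\langle p\,(u-\langle u\rangle)\big\rangle\ge0 .
\]
The left--hand side of the inequality is $-\frac12$ times the double average of
\[
(u-u')\int_{u'}^u\Big(\xi-\frac{u+u'}2\Big)f'(\xi)\,d\xi .
\]
This expression is nonnegative, and vanishes only if $f$ is affine between $u'$ and $u$. Thus $\langle f\rangle=f(\langle u\rangle)$, that is, $\varphi_s+f(\varphi_x)=0$ at $z_0$.

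\smallskip\noindent
\textsl{Step 2.} It follows that $\psi$ is given by the Hopf--Lax formula, and that $u$ is the Kruzhkov solution (see \cite[\S\S3.3, 3.4, 10.3]{Ev} and \cite{KR}). Since $f'\le0$, the value of $\psi$ at $x$ depends only on the data on $[x,\infty)$. This proves (a). The function $\psi^0$ is a stationary solution, so the bound in (b) persists by comparison.

Finally, suppose that $\psi_x(s_0+\tau,x)=u=-\beta-z$ with $z>0$. The Hopf--Lax formula gives
\[
\psi(s_0,x)\ge\psi(s_0+\tau,x)=\psi\big(s_0,x-\tau f'(u)\big)+\tau\big(uf'(u)-f(u)\big).
\]
Comparing with $\psi^0$, we find $\tau\gamma\,(zH''(z)-H'(z))\le2P$. The function $zH''(z)-H'(z)$ is positive and strictly increasing for $z>0$. Hence $z\le\beta$ if $\tau\ge C_kP$.
\end{proof}

\subsection{Damping}
The \emph{active time} is the total time during which gates (K) or (R$_\pm$) have acted. Let $P$ be an upper bound for the active time so far. The \emph{damping} $\mathcal D(\beta)$ consists of the six gates (D) of a given level $k$ with threshold $\beta\ge b$, each acting for a time $C_kP$.

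\begin{lemma}\label{l:damp}
At the end of $\mathcal D(\beta)$ we have $|W|_\infty\le2\beta$ a.e.\ in $\R$.
\end{lemma}

\begin{proof}
Let $\Psi(s,x):=\int_{-\infty}^xW(s,x')\,dx'$. Let $\Psi^0$ be the same function for the free motion of $\bar W$; its components are $b$--Lipschitz in $x$. Since $|G-\nabla\phi_0|\le1$, the sup norm of each component of $\Psi-\Psi^0$ grows at most at rate $1$. It does not grow during the free motion, nor during a gate (D), by Lemma~\ref{l:D}(b). It is therefore bounded by the active time. Now apply Lemma~\ref{l:D}(b) six times, together with the maximum principle.
\end{proof}

\section{Operations behind a front}\label{s:op}

\begin{definition}
A point $X$ is a \emph{front} at time $s$ if $W(s,x)=(\bar v(x),0,0)$ for a.e.\ $x>X$. The corresponding \emph{profile} is $\omega(\xi):=w(s,X-\xi)$, $\xi>0$.
\end{definition}

Each operation below prescribes the program on a time interval, and prescribes $\bar v$ on the interval swept by the front. Unless otherwise stated, $\bar v=0$ there. These prescriptions do not depend on the solution.

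During the free motion the front moves with speed $1$ and the profile does not change. After a free motion of duration $Z$ we have $v=y=0$ for $0<\xi<Z$. During $\mathcal D(\beta)$ the front also moves with speed $1$. By Lemma~\ref{l:D}(a), the profile is then unchanged on every interval $(0,\xi_0)$ on which $|\omega|\le\beta$.

Every pass and every echo, as defined below, is followed by $\mathcal D(2b)$. We fix a level $k\ge\log_2(1/b)$ and we set
\[
a:=b/3200 .
\]
The symbol $C_k$ denotes constants which depend only on $k$ and $b$.

We say that $\tilde\omega\in L^1(0,\tilde\xi)$ is a \emph{reparametrization} of $\omega\in L^1(0,\xi)$ if $\omega=(\tilde\omega\circ\Xi)\,\Xi'$ for an increasing bi--Lipschitz map $\Xi$ of $(0,\xi)$ onto $(0,\tilde\xi)$. This preserves the $L^1$ norm, which we call the \emph{mass}, and the sup norm of the primitive vanishing at $0$.

\subsection{Passes and sorting}
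Let $h\colon[0,Z]\to\R$ be Lipschitz, with $|h|\le\kappa b$. Extend it continuously and affinely to $[-Z,0]$ and to $[Z,2Z]$, with $h(-Z)=h(2Z)=0$. A \emph{pass} of length $Z$ and shape $h$ consists of three parts.
\begin{enumerate}
\item Free motion for a time $2Z$. Let $X$ be the resulting front, and set $\kappa\bar v(X+2Z-\xi):=h(\xi)$ for $-Z\le\xi\le2Z$.
\item The gate (K), for a time $\int_X^{X+2Z}(1+\kappa\bar v)\,dx$.
\item Free motion for a time $Z$.
\end{enumerate}

\begin{lemma}\label{l:pass}
After a pass, $X+3Z$ is a front. On $(0,Z)$ the new profile $\tilde\omega$ is the reparametrization of an initial part of $\omega$ given by
\begin{equation}\label{f:pass}
\int_0^{\tilde\xi}(1+h)=\int_0^\xi\sqrt{1+\kappa^2\omega^2},\qquad
\tilde\omega(\tilde\xi)=\frac{(1+h(\tilde\xi))\,\omega(\xi)}{\sqrt{1+\kappa^2\omega(\xi)^2}} .
\end{equation}
\end{lemma}

\begin{proof}
When (K) starts, $\rho=1+\kappa\bar v$ on $(X,\infty)$, and $\rho(X-\xi)=\sqrt{1+\kappa^2\omega(\xi)^2}$ for $0<\xi<2Z$. By Lemma~\ref{l:K}, the front moves to $X+2Z$. The curve issuing from $X-\xi$ ends at $X+2Z-\tilde\xi$, with $\tilde\xi$ as in \eqref{f:pass}. Note that $\tilde\xi\le Z$ implies $\xi<2Z$. Since $w/\rho$ is constant along this curve, the second formula follows.
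\end{proof}

The next lemma gathers a limited amount of mass near the front and removes almost all the mass behind it.

\begin{lemma}[Sorting]\label{l:sort}
Let $0<\ell\le L$, $L'\ge4\ell$ and $0<\delta<1$. There is a sequence of at most $C_k\log\big(LL'/(\delta\ell^2)\big)$ passes, of length at most $4LL'/\ell$ and with $|\bar v|\le2\kappa a^2$, having the following property. If the initial profile satisfies $|\omega|\le2b$, then the final profile $\tilde\omega$ satisfies:
\begin{itemize}
\item[(a)] $|\tilde\omega|\le2a$ on $(0,L')$, and $\|\tilde\omega\|_{L^1(\ell,L')}\le\delta a\ell$;
\item[(b)] $\tilde\omega|_{(0,\ell)}$ is a reparametrization of $\omega|_{(0,\xi^*)}$ for some $\xi^*>0$;
\item[(c)] $\|\tilde\omega\|_{L^1(0,\ell)}\ge\min\{\|\omega\|_{L^1(0,L)},\,a\ell/2\}$.
\end{itemize}
\end{lemma}

\begin{proof}
\textsl{Step 1.} Define $\mu>0$ by $(1+\mu)^2=1+\kappa^2a^2$. Let $J$ be the least integer with $\Gamma:=(1+\mu)^J\ge2L/\ell$. Perform $J$ passes of length $Z=\Gamma L'$ and constant shape $\mu$.

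We claim that, after $j$ passes, the profile on $(0,Z(1+\mu)^{-j})$ is obtained by iterating \eqref{f:pass} and is bounded by $2b$. Indeed, \eqref{f:pass} gives $\xi\le(1+\mu)\tilde\xi$ and $|\tilde\omega|\le\max\{|\omega|,a\}$. Hence the claim follows by induction, because the dampings do not affect these intervals.

Let $\Xi_j$ be the map after $j$ passes. By \eqref{f:pass},
\[
(\Xi_{j+1}')^2=\frac{(\Xi_j')^2+\kappa^2\omega^2}{(1+\mu)^2},
\qquad\text{whence}\qquad
(\Xi_J')^2=\Gamma^{-2}+(1-\Gamma^{-2})\frac{\omega^2}{a^2}.
\]
Since $\Gamma\ge2$, the new profile is bounded by $2a$ on $(0,L')$. Moreover
\[
\Xi_J(\xi)\le\xi/\Gamma+\|\omega\|_{L^1(0,\xi)}/a .
\]
Thus every interval $(0,\xi)$ with $\xi\le L$ and mass at most $a\ell/2$ is mapped into $(0,\ell)$. So (b) and (c) hold at this point.

\smallskip\noindent
\textsl{Step 2.} Define $\mu'>0$ by $(1+\mu')^2=1+4\kappa^2a^2$, so that $\mu\le\mu'\le2\kappa^2a^2$. Let $0<\nu\le\ell$. Perform $J'$ passes of length $L'$, whose shape is $\mu'$ on $[0,\ell]$, is $-\mu'$ on $[\ell+\nu,L']$, and is affine in between.

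Since $\int_0^{L'}h\le0$, the points which land in $(0,L')$ come from $(0,L')$. By \eqref{f:pass} the bound $2a$ is preserved there, and consequently $(0,\ell)$ is mapped into itself. So (b) and (c) remain true.

Consider now a point which ends in $(\ell,L')$. It has never landed in $(0,\ell)$. If it has always landed in $(\ell+\nu,L')$, the final profile at this point is at most $2a(1-\mu')^{J'}$ in modulus. Otherwise it has landed at least once in $[\ell,\ell+\nu]$, and such points carry a total mass at most $2a\nu J'$. Therefore
\[
\|\tilde\omega\|_{L^1(\ell,L')}\le2aL'(1-\mu')^{J'}+2a\nu J' .
\]
We obtain (a) by choosing first $J'\le C_k\log(L'/(\delta\ell))$ and then $\nu$.
\end{proof}

\subsection{Echoes}
Profiles are extended by zero to $\xi<0$. Let $0<d\le Z$. An \emph{echo} of length $Z$ and delay $d$ consists of a free motion for a time $Z$, followed by (R$_+$) and then by (R$_-$), each for a time $d/2$. The front moves with speed $1$ throughout.

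Let $\mathsf S\omega:=\omega(\cdot-d)$. In the frame of the front, the gate (R$_\pm$) acts on $(w,y)$ through the matrix
\[
\begin{pmatrix}
\cos^2\theta+\sin^2\theta\;\mathsf S&\pm\sin\theta\cos\theta\,(1-\mathsf S)\\
\pm\sin\theta\cos\theta\,(1-\mathsf S)&\sin^2\theta+\cos^2\theta\;\mathsf S
\end{pmatrix}.
\]
When the gates start, $y=0$ for $\xi<Z$. Hence on $(0,Z)$ the new profile is $(p_0+p_1\mathsf S+p_2\mathsf S^2)\omega$, where
\[
p_0=\cos^2\theta\cos2\theta,\qquad p_1=\sin^22\theta,\qquad p_2=-\sin^2\theta\cos2\theta .
\]
We have $p_0+p_1+p_2=1$, while $\lambda:=|p_0|+|p_1|+|p_2|$ belongs to $(1,2)$. Let $r=r(k)$ be the least integer such that $\Lambda:=\lambda^r\ge800$. Then $\Lambda\le1600$ and $3^r\ge800$.

\begin{lemma}[Copying]\label{l:copy}
Let $|\omega|\le2a$ on $(0,3^r\ell)$. Perform $r$ echoes of length $3^r\ell$, with delays $\ell,3\ell,\dots,3^{r-1}\ell$. Then on $(0,3^r\ell)$ the new profile is bounded by $b$ and equals
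\[
\sum_{0\le n<3^r}e_n\,\omega(\cdot-n\ell).
\]
The coefficients satisfy
\begin{equation}\label{f:e}
\sum_n|e_n|=\Lambda,\qquad|e_n|\le1,\qquad0\le\sum_{n<N}e_n\le2\quad\text{for every }N .
\end{equation}
\end{lemma}

\begin{proof}
On $(0,3^r\ell)$ all the intermediate profiles are bounded by $2a\Lambda\le b$, so the dampings do not affect them. The coefficient $e_n$ is the product of the numbers $p_j$ corresponding to the $r$ digits of $n$ in base $3$. This gives the first two relations.

The third one follows by induction on $r$. According to the leading digit, a partial sum has one of the forms
\[
p_0\Sigma,\qquad p_0+p_1\Sigma,\qquad p_0+p_1+p_2\Sigma=1+|p_2|(1-\Sigma),
\]
where $\Sigma\in[0,2]$ is a partial sum for $r-1$. All three belong to $[0,2]$, since $\theta\le1/10$.
\end{proof}

\section{Main result}\label{s:main}

\subsection{The initial datum}\label{ss:datum}
Given $\varepsilon>0$, we fix $b$ small. We also fix a level $k_*\ge\log_2(1/b)$ so large that all the gates of level at least $k_*$ correspond to values $c\le b$.

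The program consists of stages indexed by $i\ge i_0$, where stage $i$ starts when stage $i+1$ ends. The stages accumulate at $s=0$, and $\bar c=0$ after stage $i_0$. Stage $i$ uses gates of a level $k_i\ge k_*$ to be chosen. Let $\hat\imath$ be the least power of two not smaller than $i$, and set
\[
\begin{gathered}
\ell_i:=4^{-i},\qquad\delta_i:=\tfrac1210^{-i},\qquad L_i:=3^{r(k_i)}\ell_i,\\
\sigma_i:=i^{10}\ell_i,\qquad P_i:=i^5\ell_i+\hat\imath^{14}\ell_{\hat\imath}.
\end{gathered}
\]
Let $X_i$ be the position of the front at the end of stage $i+1$. Stage $i$ consists of the following steps, in which all the dampings use the bound $P=P_i$.
\begin{enumerate}
\item If $i$ is a power of two, we place a \emph{seed} in $(X_i+5\sigma_i,X_i+6\sigma_i)$. This is a smooth, compactly supported bump of $\bar w$ with
\[
\int\bar w=\mu_i:=10^{-i}a\ell_i,\qquad0\le\bar w\le2\mu_i/\sigma_i .
\]
We set $\bar v=0$ on $(X_i,X_i+11\sigma_i)$, we take $X_i+11\sigma_i$ as the new front, and we put $L:=L_{i+1}+11\sigma_i$. If $i$ is not a power of two, we just put $L:=L_{i+1}$.
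\item Sorting, with parameters $\ell=\ell_i$, $L$, $L'=L_i$ and $\delta=\delta_i$.
\item Copying, with $\ell=\ell_i$.
\item The damping $\mathcal D(b)$.
\end{enumerate}
Outside the seeds we set $\bar w=0$.

We check that these prescriptions are consistent. By Lemmas~\ref{l:sort} and~\ref{l:copy}, if $L\le1$ then stage $i$ has active time at most $C_{k_i}\,iL$ and duration at most $C_{k_i}\,i(L+P_i)$. For $i_0$ large, we can let $k_i$ increase to infinity so slowly that
\[
C_{k_i}\le i,\qquad3^{r(k_{i+1})}\le i\qquad\text{for all }i\ge i_0 .
\]
Then $L\le12\sigma_i$ if $i$ is a power of two, and $L\le i\ell_i$ otherwise. In both cases $\ell_i\le L\le1$, for $i_0$ large.

In the following sums $j$ and $p$ are powers of two, and $i_0$ is large. The active time up to the end of stage $i$ is at most
\[
\sum_{n\ge i}n^3\ell_n+\sum_{p\ge\hat\imath}12\,p^{12}\ell_p\le P_i ,
\]
as the dampings require. The time $s_j$ at which stage $j$ starts satisfies
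\begin{equation}\label{f:time}
s_j\le\sum_{n>j}2n^7\ell_n+\sum_{p\ge2j}2p^{17}\ell_p\le\sigma_j .
\end{equation}
In particular, the durations are summable. In every operation the front moves by at most twice the duration, and the jumps $11\sigma_j$ are summable too. Hence the positions $X_i$ are defined by convergent series, and $X_i\to0$.

This defines $\bar c$ and $\bar W$, and they satisfy the assumptions of Section~\ref{ss:red}. Since $k_i\to\infty$, the values of $\bar c$ and the bounds $2\kappa_{k_i}a^2$ on $\bar v$ tend to zero at the origin, and so do the heights of the seeds. Thus, for $b$ small, the datum \eqref{f:U0} satisfies Theorem~\ref{t:main}(a).

\subsection{Nonexistence}

\begin{proof}[Proof of Theorem~\ref{t:main}{\rm(b)}]
Assume that a bounded entropy solution exists on $(0,T)$, and let $W$ be given by Lemma~\ref{l:red}.

\smallskip\noindent
\textsl{Step 1: localization.} Let $j$ be a large power of two. We have $\bar W=0$ on $(X_j,X_j+5\sigma_j)$ and on $(X_j+6\sigma_j,X_j+11\sigma_j)$. By Lemma~\ref{l:cone} and \eqref{f:time}, for $s\le s_j$ the solution vanishes on the two \emph{gaps}
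\[
(X_j+2\sigma_j,\,X_j+3\sigma_j),\qquad(X_j+8\sigma_j,\,X_j+9\sigma_j).
\]
Fix a power of two $j_*\ge4$, so large that this holds for all $j\ge j_*$ and that $k_i\ge\operatorname{ess\,sup}|W|_\infty$ for $i>j_*$. Cut $W$ at the first gap of index $j_*$. We obtain a solution on $(0,s_{j_*})\times\R$ which satisfies \eqref{f:range}. By Lemma~\ref{l:damp}, we have $|W|_\infty\le2b$ at the beginning of every stage $i>j_*$.

\smallskip\noindent
\textsl{Step 2: fronts and seeds.} Let $j>j_*$ be a power of two. While following the stages $j\ge i>j/2$, we also cut $W$ at the first gap of index $j/2$. This removes the later seeds and changes nothing on the left. By Lemma~\ref{l:cone}, the point $X_j+11\sigma_j$ is then a front at time $s_j$. Hence the results of Section~\ref{s:op} apply to all these stages.

Between the two gaps of index $j$, the integral of $w$ is conserved and the integral of $|W|^2$ does not increase. Initially they are equal to $\mu_j$ and at most $2\mu_j^2/\sigma_j$, respectively. In the rest of $(X_j,X_j+11\sigma_j)$ we have $w(s_j,\cdot)=0$. By the Cauchy--Schwarz inequality, the profile $\omega$ at the beginning of stage $j$ satisfies
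\begin{equation}\label{f:seed}
\mu_j\le\|\omega\|_{L^1(0,11\sigma_j)}\le5\mu_j .
\end{equation}
For $\xi>11\sigma_j$ it is the translate of the profile left by stage $j+1$.

For $i>j_*$, let $z_i$ be the restriction to $(0,\ell_i)$ of the profile just after the sorting in stage $i$. Extend it by zero, and set
\[
m_i:=\frac{\|z_i\|_{L^1}}{a\ell_i}\in[0,2].
\]
We apply Lemmas~\ref{l:sort}(a) and~\ref{l:copy}, and note that the final damping does not affect $(0,L_{i+1})$. On this interval, the profile left by stage $i+1$ is
\begin{equation}\label{f:train}
\sum_ne_n\,z_{i+1}(\cdot-n\ell_{i+1})+E,\qquad\|E\|_{L^1}\le\Lambda\delta_{i+1}a\ell_{i+1}.
\end{equation}
Here $e_n$ and $\Lambda\in[800,1600]$ refer to the level $k_{i+1}$. The copies in the sum have disjoint supports. Hence the mass of \eqref{f:train} is at least
\begin{equation}\label{f:mass}
\Lambda(m_{i+1}-\delta_{i+1})\,a\ell_{i+1}=\tfrac14\Lambda(m_{i+1}-\delta_{i+1})\,a\ell_i .
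\end{equation}

\smallskip\noindent
\textsl{Step 3: a lower bound.} We claim that
\begin{equation}\label{f:lower}
m_i\ge1/2\qquad\text{for every }i>j_* .
\end{equation}
If $m_{i+1}\ge10^{-(i+1)}=2\delta_{i+1}$, then \eqref{f:mass} and Lemma~\ref{l:sort}(c) give
\[
m_i\ge\min\{1/2,\,100\,m_{i+1}\}\ge10^{-i}.
\]
If $j$ is a power of two, then $m_j\ge10^{-j}$, by \eqref{f:seed} and Lemma~\ref{l:sort}(c). By induction, $m_i\ge\min\{1/2,\,100^{j-i}10^{-j}\}$ for $j_*<i\le j$. Letting $j\to\infty$ we obtain \eqref{f:lower}.

\smallskip\noindent
\textsl{Step 4: an upper bound.} We say that a function $z$ on an interval $(0,\ell)$ is \emph{of type} $(\alpha,\pi)$ if
\[
z=z^\flat+\psi',\qquad\|z^\flat\|_{L^1}\le\alpha,\qquad\psi(0)=0,\qquad\|\psi\|_\infty\le\pi .
\]
This property is preserved by reparametrization. We claim that, if $z_{i+1}$ is of type $(\alpha,\pi)$, then $z_i$ is of type
\begin{equation}\label{f:type}
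\big(20\,\alpha+25\cdot10^{-i}a\ell_i,\ 3\pi\big).
\end{equation}

By Lemma~\ref{l:sort}(b), $z_i$ is a reparametrization of an initial part of the profile at the beginning of stage $i$. This part has mass at most $2a\ell_i$. By \eqref{f:mass} and \eqref{f:lower}, the whole of \eqref{f:train} has a larger mass. So the part consists of the seed, or a portion of it, if $i$ is a power of two, followed by an initial portion of \eqref{f:train}.

Let this portion meet the copies with $n<N$. It contains all of them except possibly the last. By \eqref{f:e} and \eqref{f:lower},
\[
\Big(\sum_{n<N}|e_n|-1\Big)\frac{a\ell_{i+1}}2\le2a\ell_i+\|E\|_{L^1}\le9a\ell_{i+1},
\]
so that $\sum_{n<N}|e_n|\le20$.

Insert the decomposition $z_{i+1}=z^\flat+\psi'$ in \eqref{f:train}. The copies of $z^\flat$ in our portion have total mass at most $20\alpha$. The seed and $E$ add at most $5\mu_i+20\cdot10^{-i}a\ell_i$. On the $n$-th interval, the primitive of the sum of the copies of $\psi'$ equals
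\[
\Big(\sum_{n'<n}e_{n'}\Big)\psi(\ell_{i+1})+e_n\,\psi(\xi-n\ell_{i+1}).
\]
By \eqref{f:e} this is bounded by $3\pi$, and \eqref{f:type} is proved.

\smallskip\noindent
\textsl{Step 5: conclusion.} Fix $i>j_*$, and let $M>i$. The function $z_M$ is of type $(0,2a\ell_M)$. Iterating \eqref{f:type}, we can write $z_i=z_M^\flat+\psi_M'$ with
\[
\|\psi_M\|_\infty\le2a\,3^{M-i}4^{-M},\qquad
\|z_M^\flat\|_{L^1}\le25\,a\ell_i\sum_{n\ge i}5^{n-i}10^{-n}=50\cdot10^{-i}a\ell_i .
\]
As $M\to\infty$ we have $\psi_M\to0$ uniformly, hence $z_M^\flat\to z_i$ in the sense of distributions. By lower semicontinuity of the $L^1$ norm, $m_i\le50\cdot10^{-i}<1/2$. This contradicts \eqref{f:lower}.
\end{proof}

\subsection{Approximating solutions}

\begin{proof}[Proof of Theorem~\ref{t:main}{\rm(c)}]
Let $j=2^n\ge i_0$. Replace $\bar c$ by zero for $s<s_j$, and $\bar W$ by zero for $x<X_j$. The corresponding datum $U_0^n$ belongs to $BV(\R)$, and $U_0^n\to U_0$ uniformly by (a).

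The new program has finitely many gates. We solve \eqref{f:P} one gate at a time, by the linear formulas, by Lemma~\ref{l:K} and by Kruzhkov's theorem. We claim that $|W|_\infty\le16b$ at all times, so that \eqref{f:range} holds throughout the construction.

The free motion and the dampings do not increase $|W|_\infty$. The active time has only decreased, so Lemma~\ref{l:damp} applies. By induction, every pass and every echo therefore starts with $|W|_\infty\le4b$.

Each gate (R$_\pm$) at most doubles this bound, which proves the claim during an echo. At the beginning of a gate (K) we have $|\rho-1|\le6\kappa b$ and $|w/\rho|\le5b$, and these bounds persist by Lemma~\ref{l:K}. They give $|w|\le6b$ and $|v|\le|\rho-1|/\kappa+|w|\le12b$. The claim is proved.

The solution so obtained satisfies the entropy inequality, and vanishes for $x<-2s$ by Lemma~\ref{l:cone}. Lemma~\ref{l:red} gives a global entropy solution $U^n$, with $\|U^n\|_\infty\le\varepsilon$ if $b$ is small.
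\end{proof}

\begin{remark}
By (b), no subsequence of $(U^n)$ converges in $L^1_{\rm loc}$ on any strip $(0,T)\times\R$. Hence every Young measure generated by a subsequence is an entropy measure--valued solution, in the sense of \cite{DP2}, which is bounded by $\varepsilon$ and has a Dirac initial datum, but is not a family of Dirac masses on any such strip. Similarly, no approximation of \eqref{f:sys} with datum $U_0$ which is consistent with the equation and with the entropy inequality can converge boundedly a.e. This applies in particular to vanishing viscosity.
\end{remark}

\begin{remark}\label{r:limits}
The flux is of class $C^\infty$ but not analytic, and its characteristic fields are not genuinely nonlinear. Theorem~\ref{t:main} does not decide whether the theorem of Glimm and Lax extends to larger genuinely nonlinear systems, and it leaves open the case $m=3$. It does not exclude unbounded solutions, nor weak solutions which violate the entropy inequality.
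\end{remark}

\end{document}
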